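\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\rme}{\mathrm{e}}
\newcommand{\rmI}{\mathrm{I}}
\newcommand{\pE}{\tilde{\mathbb{E}}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\abs}[1]{|{#1}|}
\newcommand{\norm}[1]{\|{#1}\|}
\newcommand{\ip}[2]{\langle{#1},{#2}\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\title{Sum-of-squares barriers for every restricted isometry\\ and every erasure-robust frame}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Random matrices have the restricted isometry property (RIP) at nearly linear sparsity, and they form numerically erasure-robust frames (NERFs) of bounded redundancy. A natural plan for matching them deterministically is to design a matrix with so much structure that an efficient computation can verify these properties. Hardness results for worst-case or random matrices do not obstruct this plan. In this paper, we show that it fails for \emph{every} matrix when the verification is a low-degree sum-of-squares proof. If an $M\times N$ matrix is RIP of order $K$, and either of its two RIP inequalities has a proof of degree $d$, then $K\leq(d\log N)^{O(1)}\max\{M^{6/7},M(M/N)^{1/6}\}$. In particular, when $N=M^2$, sparsity $M^{6/7+\varepsilon}$ requires polynomial degree. We also show that no family of frames of bounded redundancy has bounded-degree proofs that it stays well conditioned after a fixed fraction of erasures. Neither result assumes randomness, tightness or incoherence. The proofs find an incoherent part inside an arbitrary matrix, and then use a cluster expansion to build fictitious sparse vectors that are correlated with it.
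\end{abstract}

\section{Introduction}

In what follows, $\Phi=[\varphi_1\ \cdots\ \varphi_N]$ is a real $M\times N$ matrix with $M\leq N$. We write $[N]:=\{1,\dotsc,N\}$, and $\Phi_\calK$ consists of the columns indexed by $\calK\subseteq[N]$. We study two ways of asking that all $K$-column submatrices be well conditioned. For $K\leq M$, the \textit{restricted isometry property} (RIP) of order $K$ with bounds $0<\alpha\leq\beta$ states that
\begin{equation}
\label{eq.RIP}
\alpha\leq\norm{\Phi x}^2\leq\beta\quad\text{for all unit $x\in\bbR^N$ with at most $K$ nonzero entries},
\end{equation}
the usual choice being $\alpha=1-\delta$ and $\beta=1+\delta$. For $K\geq M$, the columns form a $(K,\alpha,\beta)$-\textit{numerically erasure-robust frame} (NERF) if
\begin{equation}
\label{eq.NERF}
\alpha\leq\sum_{n\in\calK}\abs{\ip{z}{\varphi_n}}^2\leq\beta\quad\text{for all unit $z\in\bbR^M$ and all $\calK$ with $\abs{\calK}=K$}.
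\end{equation}

Random matrices are RIP for $K$ of order $M/\log N$~\cite{BDDW}. They also give NERFs that tolerate a fixed fraction of erasures while $N/M$ and $\beta/\alpha$ stay bounded~\cite{FM,Wang}. Explicit constructions have lagged behind. For RIP, Bourgain et al.~\cite{BDFKK} first passed $K=\sqrt M$, and K\"ummerle and Mixon~\cite{KM} recently reached $K=M^{2/3-o(1)}$. For a NERF with the parameters above, the range of $\Phi^*$ is a Euclidean section of $\ell_1^N$ of proportional dimension and bounded distortion. In the explicit sections of~\cite{Indyk,GLR}, either the redundancy or the distortion bound grows with the dimension.

Fickus, Jasper, Mixon and Peterson~\cite{FJMP} approached these problems by designing a matrix together with the computation that verifies it. They did this for highly symmetric frames of large redundancy, and called for tractable algorithms that control all submatrices at once. How far can such a program go? Certifying RIP is NP-hard in the worst case~\cite{BDMS,TP} and appears to be hard for random matrices~\cite{DKWB}, but a designer needs only one easy instance of each size. Limits that apply to every matrix have been known for particular tests. The linear and semidefinite tests for sparse recovery in~\cite{JN,dAEG} stop at order $\sqrt M$, and arguments that use only the absolute values of the Gram matrix stop at $M^{2/3}$~\cite{KM}.

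In this paper, we prove such limits for the sum-of-squares hierarchy. To be precise, encode the vectors in~\eqref{eq.RIP} by the equations $\norm{x}^2=1$, $s_n^2=s_n$ and $s_nx_n=x_n$, together with the inequality $g:=K-\sum_ns_n\geq0$. A \textit{degree-$d$ proof} that a polynomial $F(x,s)$ is nonnegative is an identity
\begin{equation}
\label{eq.SoS}
F=\sum_ip_i^2+g\sum_jq_j^2,\qquad\deg p_i,\ \deg q_j\leq d,
\end{equation}
modulo the ideal generated by the equations. For RIP, $F$ is $\norm{\Phi x}^2-\alpha$ or $\beta-\norm{\Phi x}^2$. For the lower NERF bound, $s$ marks the erasures: the equations are $\norm{z}^2=1$ and $s_n^2=s_n$, while $g:=N-K-\sum_ns_n$ and $F:=\sum_n(1-s_n)\ip{z}{\varphi_n}^2-\alpha$. Searching for~\eqref{eq.SoS} is a semidefinite program of size $N^{O(d)}$. Gershgorin's bound is a proof of degree two. The coefficients in~\eqref{eq.SoS} may depend on $\Phi$ in any way, so a proof can exploit symmetry and phase cancellation. It can also use any true eigenvalue bound for a matrix indexed by monomials of degree at most $d$, however deep the reason for that bound.

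Our first main result (Theorem~\ref{thm.RIP}) states that if~\eqref{eq.RIP} holds and \emph{either} of its inequalities has a degree-$d$ proof, then
\begin{equation}
\label{eq.main}
K\leq\bigl(2d\tfrac{\beta}{\alpha}\log 3N\bigr)^{C}\max\bigl\{M^{6/7},\ M(\tfrac MN)^{1/6}\bigr\}
\end{equation}
for an absolute constant $C$. Our second (Theorem~\ref{thm.NERF}) states that when the degree, the redundancy and the erasure rate are fixed, the best provable value of $\beta/\alpha$ in~\eqref{eq.NERF}, over all frames, tends to infinity with $M$.

The closest technical precedents extend given second moments to higher degree over the hypercube, under incoherence hypotheses. Mohanty, Raghavendra and Xu~\cite{MRX} reached degree four, and Kunisky~\cite{Kunisky} used sums over forests to reach slowly growing degree in a high-rank regime. Ghosh et al.~\cite{GJJPR} reached polynomial degree for random instances. We borrow three ideas: the treatment of graph sums as operator products by Mingo and Speicher~\cite{MS}, the expansion of correlation functions in pair correlations from the theory of liquids~\cite{Stell}, and the factorization along minimum vertex separators of Barak et al.~\cite{BHKKMP}.

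In the next section, we estimate graph sums of incoherent matrices; this is where the exponents in~\eqref{eq.main} originate. In Section~3, we assemble these sums into a signed point process that is nonnegative on low-degree squares. Section~4 converts this process into fictitious sparse vectors. In Section~5, we remove the incoherence hypothesis, in two different ways, and prove the main results.

\section{Estimating graph sums of incoherent matrices}

To rule out~\eqref{eq.SoS}, it suffices to find a linear functional that is nonnegative on its right side and negative on $F$. Ours will imitate a random sparse vector whose correlation matrix is $\rmI+E$. For $0<\mu<1$ and $L\geq2$, call a real symmetric $N\times N$ matrix $E$ \textit{$(\mu,L)$-incoherent} if it has zero diagonal and
\begin{equation*}
\max_{n,n'}\abs{E(n,n')}\leq\mu,\qquad\norm{E}\leq L,\qquad\rmI+E\succeq L^{-1}\rmI.
\end{equation*}
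We fix such a matrix until Section~5.

A \textit{marked graph} is a finite graph $G$ with vertex set $V$ and two subsets $A,B\subseteq V$, which may overlap. The vertices in $A\cup B$ are \textit{roots}, and the others are \textit{internal}. Throughout, $m$ is the number of edges and $\iota$ is the number of internal vertices. Define an operator $Z_G$ from $\ell_2([N]^A)$ to $\ell_2([N]^B)$ by
\begin{equation*}
\ip{Z_G\phi}{\phi'}:=\sum_{i:V\to[N]}\phi(i|_A)\,\phi'(i|_B)\prod_{\text{edges }uv}E(i(u),i(v)).
\end{equation*}

We evaluate this sum one vertex at a time. A \textit{sweep} is a linear order on $V$ in which every $v\notin A$ has an earlier neighbor and every $v\notin B$ has a later one. For $u\notin B$, let $\partial u$ be the last neighbor of $u$, and put $r_v:=\abs{\partial^{-1}(v)}$. Let $n_0$ count the vertices $v\notin A$ with $r_v=0$. Let $j$ count the vertices $v$ that are joined by a multiple edge to some $u\in\partial^{-1}(v)$.

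\begin{lemma}
\label{lem.sweep}
If a loopless marked multigraph has a sweep, then $\gamma:=m-\abs{V\setminus B}-n_0$ satisfies $\gamma\geq j$ and $\norm{Z_G}\leq L^m\mu^{\gamma-j}$.
\end{lemma}

\begin{proof}
We write $Z_G$ as a product of one operator per vertex. At step $v$, introduce the variable $i(v)$ if $v\notin A$, multiply by the entries on the $m_v$ edges from $v$ to earlier vertices, and sum over $i(u)$ for all $u\in\partial^{-1}(v)$. This operator is block diagonal in the variables that are present both before and after the step.

Each row of the entrywise power $E^{\circ k}$ has Euclidean norm at most $L\mu^{k-1}$. If $v\in A$, each block is therefore a row vector of norm at most $L^{r_v}\mu^{m_v-r_v}$. If $v\notin A$ and $r_v=0$, each block is a column of norm at most $L\mu^{m_v-1}$.

Otherwise, let $k_1,\dotsc,k_{r_v}$ be the multiplicities of the edges from $v$ to $\partial^{-1}(v)$. Each block is a diagonal matrix of norm at most $\mu^{m_v-\sum k_l}$ times a matrix $Y$, where $YY^*$ is the entrywise product of the matrices $(E^{\circ k_l})^2$. Schur's inequality $\norm{P\circ Q}\leq\norm{P}\max_nQ(n,n)$ for $Q\succeq0$ gives
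\begin{equation*}
\norm{Y}\leq\norm{E^{\circ k_1}}\prod_{l\geq2}L\mu^{k_l-1}.
\end{equation*}
Here $\norm{E}\leq L$, and absolute row sums give $\norm{E^{\circ k}}\leq L^2\mu^{k-2}$ for $k\geq2$. So the block has norm at most $L^{m_v}\mu^{m_v-r_v}$, with one fewer power of $\mu$ if $v$ is counted by $j$. All of these exponents are nonnegative. Since $\sum m_v=m$ and $\sum r_v=\abs{V\setminus B}$, multiplying the bounds gives the result.
\end{proof}

We now identify graphs for which $\gamma$ is proportional to $m$. A simple graph with a set of roots is \textit{admissible} if every nonempty set of internal vertices has at least three neighbors outside that set. A marked graph is \textit{linked} if each component meets both $A$ and $B$. It is \textit{balanced} if $\abs{A}=\abs{B}=w$ and there are $w$ vertex-disjoint paths from $A$ to $B$, where a single vertex counts as a path.

\begin{lemma}
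\label{lem.gain}
Let $G$ be admissible, with every internal vertex of degree at least four.
\begin{enumerate}
\item[(i)] If $G$ is balanced, then $\norm{Z_G}\leq L^m\mu^{\ell/3}$, where $\ell:=m-\abs{V\setminus B}$.
\item[(ii)] Form $G'$ by identifying some roots of $G$, possibly none, so that $q$ roots remain. For any marking of these roots that makes $G'$ linked, $\norm{Z_{G'}}\leq L^m\mu^{\max\{0,\,(m-\iota)/3-4q\}}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given a sweep, let $c_v$ equal $\deg v-r_v$ if $v\in A$, equal $\deg v-r_v-1$ if $v\notin A$ and $r_v>0$, and equal $\deg v-4$ otherwise. Then
\begin{equation}
\label{eq.charges}
\sum_vc_v=2m-\abs{V\setminus A}-\abs{V\setminus B}-3n_0.
\end{equation}
Note that $\deg v-r_v$ is at least the number of later neighbors of $v$. Hence $c_v\geq0$ for internal $v$, and $c_v\geq-4$ for all $v$.

For (i), list the $w$ paths one after another; together they contain all the roots. Any component of the unlisted vertices has two listed neighbors $u<u'$. Choose a path from $u$ to $u'$ through this component and insert its interior, in order, just after $u$. Repeating this gives a sweep. Finally, move the degree-one vertices of $B\setminus A$ to the end. Each of these is adjacent only to its predecessor on its own path, and so now has $r_v=1$.

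The sum~\eqref{eq.charges} equals $3\gamma-\ell$, and $j=0$. It thus suffices to show that the $c_v$ have nonnegative sum on each of the $w$ paths. This is clear for a single vertex, so consider a path from $a$ to $b\neq a$. We have $c_a\geq1$. If $r_b>0$, then $c_b\geq-1$ and we are done. If $r_b=0$, then $\deg b\geq2$ and so $c_b\geq-2$. In this case the predecessor of $b$ has at least two later neighbors; let $u$ be the first vertex on the path with this property. If $u=a$, then $c_a\geq2$. Otherwise $u$ is the last neighbor of its predecessor, so $r_u>0$ and $c_u\geq1$. This proves (i).

Taking both $A$ and $B$ to be the set of all roots in (i) shows that, for any fixed values of $i$ at the roots,
\begin{equation}
\label{eq.pointwise}
\Bigl|\sum_{i\text{ on internal vertices}}\ \prod_{uv}E(i(u),i(v))\Bigr|\leq L^m\mu^{(m-\iota)/3}.
\end{equation}

For (ii), a loop makes $Z_{G'}$ vanish, so assume there is none. A component of the internal vertices whose neighbors have all been identified contributes a diagonal factor, which is bounded by~\eqref{eq.pointwise} with its own $m$ and $\iota$. We may therefore delete all such components. Every nonempty set of internal vertices then has at least two outside neighbors.

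List one path from $A$ to $B$ in each component of $G'$. A component $X$ of the unlisted vertices has a listed neighbor $u$. If $X$ meets $A$, insert a path in $X$ from $A$ to a neighbor of $u$ just before $u$. If $X$ meets $B$, do the mirror image. Otherwise, proceed as in (i). This produces a sweep, and~\eqref{eq.charges} gives
\begin{equation*}
3\gamma-(m-\iota)=\sum_vc_v+\iota+\abs{V\setminus A}-2\abs{V\setminus B}\geq-6q.
\end{equation*}
Every multiple edge meets a root, so a vertex counted by $j$ is a root or the last neighbor of one. Thus $j\leq2q$, and Lemma~\ref{lem.sweep} gives (ii).
\end{proof}

\section{A signed point process with prescribed correlations}

In this section, we think of a sparse vector as a configuration of charged particles. For now, we allow several particles to occupy the same coordinate. Our sums then have no distinctness constraints, which makes the separator factorization exact.

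Fix a density $0<\rho\leq\frac1{100}$. Let $\Xi:=[N]\times\{\pm1\}$ carry the measure that gives each point mass $\rho/2$; integrals over $\Xi$ are with respect to this measure. Put $h((n,\sigma),(n',\sigma')):=\sigma\sigma'E(n,n')/\rho$. Given an integer $T\geq2$, we set
\begin{equation}
\label{eq.hyp}
\theta:=\frac{L^4\mu^{1/3}}{\rho},\qquad\tau:=\lceil30T^2\log_2\tfrac1\mu\rceil,\qquad\text{and assume}\quad\theta\leq(100\tau TL)^{-8}.
\end{equation}
In particular, $\mu\leq1/(2TL)$. For $f:\Xi\to\mathbb{C}$, define the polynomial
\begin{equation*}
\calW(f):=\sum_G\frac1{\abs{\Aut G}}\int_{\Xi^V}\prod_{\text{roots }v}f(\xi_v)\prod_{\text{edges }uv}h(\xi_u,\xi_v),
\end{equation*}
where $G$ runs over isomorphism classes of nonempty connected admissible graphs with at most $\tau$ edges. A graph with an internal vertex of odd degree contributes zero, by summing over the sign of that vertex. So whenever we estimate a term, we may assume that internal degrees are at least four, and hence that $m-\iota\geq m/2$.

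For a configuration $\omega:\Xi\to\{0,1,2,\dotsc\}$, let $e_f(\omega):=\prod_\xi(1+f(\xi))^{\omega(\xi)}$. Expanding the entire function $\rme^{\calW}$ in powers of the variables $1+f(\xi)$ defines a real signed measure $\Lambda$ on configurations, with absolutely convergent exponential moments, such that
\begin{equation*}
\Lambda(e_f)=\rme^{\calW(f)}.
\end{equation*}
Admissible graphs with at most two roots have no internal vertices, so $\calW(f)=\int f+\frac12\iint h\,(f\otimes f)$ up to terms of order three. Thus $\Lambda(1)=1$, and the net charges $\chi(n):=\omega(n,1)-\omega(n,-1)$ satisfy
\begin{equation}
\label{eq.cov}
\Lambda(\chi\chi^*)=\rho(\rmI+E).
\end{equation}

There are at most $(8m)^{2m}$ marked graphs with $m$ edges and no isolated vertices. By~\eqref{eq.pointwise}, the coefficients of $\calW(f)$ are therefore dominated in absolute value by those of $\Psi(\int f)$, where
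\begin{equation}
\label{eq.majorant}
\Psi(a):=a+\sum_{m=1}^{\tau}(8m)^{2m}\theta^{m/2}(1+a)^{2m}\leq a+1\qquad\text{for }0\leq a\leq T.
\end{equation}
The coefficients of $\rme^{\calW(f)}$ are likewise dominated by those of $\rme^{\Psi(\int f)}$.

To show that $\Lambda$ is nonnegative on squares, we cut graphs into three pieces. A \textit{separator} is a set of vertices that meets every path from $A$ to $B$. By Menger's theorem, if the minimum size of a separator is $w$, then there are $w$ disjoint such paths, and each minimum separator has exactly one vertex on each. There is a unique \textit{leftmost} minimum separator, which meets every path from $A$ to any minimum separator, and similarly a unique rightmost one; see~\cite{BHKKMP}.

A \textit{left graph} is an admissible linked graph in which $B$ is the only minimum separator, no edge lies within $B$, and every vertex outside $B$ is joined to $A$ by a path avoiding $B$. \textit{Right graphs} are their mirror images. A \textit{middle graph} is an admissible balanced graph. We \textit{glue} two marked graphs by identifying the set $B$ of the first with the set $A$ of the second along a bijection, keeping the two outer marks.

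\begin{lemma}
\label{lem.factor}
Gluing a left, a middle and a right graph gives an admissible linked graph, and every admissible linked graph has exactly one such decomposition.
\end{lemma}

\begin{proof}
Let $G$ be admissible and linked, with leftmost and rightmost minimum separators $S$ and $S'$. Let $X$ be the set of vertices joined to $A$ by a path avoiding $S$. Let $G_1$ have vertex set $X\cup S$, all edges meeting $X$, and marks $(A,S)$. Define $X'$ and $G_3$ symmetrically. Let $G_2$ be the graph induced on the complement of $X\cup X'$, with marks $(S,S')$. The sets $X$ and $X'$ avoid every minimum separator, and so are disjoint and nonadjacent. Thus the three pieces glue to $G$.

An internal vertex of a piece is internal in $G$ and has the same neighbors there, so the pieces are admissible. The $w$ disjoint paths show that $G_2$ is balanced and that every vertex of $S$ is joined to $A$ in $G_1$. A component of $G_1$ missing $S$ would be a component of $G$ missing $B$, so $G_1$ is linked. A separator of $G_1$ of size at most $w$ is a minimum separator of $G$, so it avoids $X$ and equals $S$. Hence $G_1$ is a left graph, and similarly $G_3$ is a right graph.

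Conversely, glue any $G_1$, $G_2$, $G_3$ along sets $S$ and $S'$ of size $w$. The result $G$ is simple. Concatenating paths shows that $G$ is linked and that $S$ and $S'$ are minimum separators. The leftmost minimum separator of $G$ separates $A$ from $S$, so it contains a separator of $G_1$ and must equal $S$. Likewise $S'$ is rightmost. The construction above therefore recovers the three pieces.

It remains to show that $G$ is admissible. If not, some connected set $Y$ of internal vertices has at most two outside neighbors. Since the pieces are admissible, $Y$ meets $S\cup S'$, say at $v\in S$. The concatenated path through $v$ begins and ends outside $Y$. So $Y$ has exactly two outside neighbors, and one of them, $u$, precedes $v$ on this path. Every path from $A$ to $B$ through $v$ uses both neighbors. Replacing $v$ by $u$ in $S$ thus gives a minimum separator, contradicting the fact that $S$ is leftmost.
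\end{proof}

\begin{theorem}
\label{thm.gas}
Under~\eqref{eq.hyp}, we have $\Lambda(p^2)\geq0$ for every real polynomial $p(\omega)$ of degree at most $T$.
\end{theorem}

\begin{proof}
For a marked graph, define $H_G:L^2(\Xi^A)\to L^2(\Xi^B)$ as we defined $Z_G$, using $h$ in place of $E$ and an integral in place of the sum. Up to isometries, $H_G$ is the tensor product of $\rho^{\abs{V}-m-(\abs{A}+\abs{B})/2}Z_G$ with a contraction acting on the signs. Let $[G]$ be the compression of $H_G$ to symmetric functions, multiplied by $\sqrt{\abs{A}!\,\abs{B}!}/\abs{\Aut G}$. We regard $[G]$ as an operator on the direct sum of the symmetric tensor powers of $L^2(\Xi)$, and call the $k$th summand \textit{level $k$}. Put $\hat f:=(f^{\otimes k}/\sqrt{k!})_{k\geq0}$.

We have $e_fe_{f'}=e_{f+f'+ff'}$. Expanding $\calW(f+f'+ff')-\calW(f)-\calW(f')$ marks each root with $f$, $f'$ or both, with each mark used at least once. Exponentiating forms disjoint unions, and so
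\begin{equation}
\label{eq.kernel}
\Lambda(e_fe_{f'})=\Lambda(e_f)\Lambda(e_{f'})\ip{\calM\hat f}{\hat f'},
\end{equation}
where $\calM$ is the sum of $[G]$ over the admissible linked graphs with at most $\tau$ edges per component. Every polynomial of degree at most $T$ is a linear combination of derivatives of $e_f$ at $f=0$ of order at most $T$. Applying this combination to both $f$ and $f'$ in~\eqref{eq.kernel}, we see that it suffices to prove $\calM\succeq0$ on levels $0,\dotsc,T$. We restrict to these levels from now on.

Call a component of a middle graph \textit{trivial} if it contains only one of the disjoint paths. By admissibility, it is then a single vertex or a single edge. Let $U$ be the sum of $[G]$ over left graphs with at most $\tau$ edges. Let $Q$ be the sum over middle graphs whose nontrivial components have at most $\tau$ edges in total.

In the product $U^*QU$, the two intermediate symmetrizations average over the gluing bijections. The automorphism groups of the three pieces act on these bijections. By Lemma~\ref{lem.factor}, the orbits correspond to isomorphism classes of glued graphs $G$, with stabilizers $\Aut G$. Hence $U^*QU$ is a sum of $[G]$ over distinct admissible linked graphs. Both it and $\calM$ include every such graph with $m\leq\tau$, and neither includes one with $m>4T\tau$.

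Lemma~\ref{lem.gain}(ii) gives $\norm{H_G}\leq\mu^{-8T}\theta^{m/2}$. So for $1\leq m\leq4T\tau$, the norms $\norm{[G]}$ of all admissible linked graphs with $m$ edges sum to at most
\begin{equation}
\label{eq.total}
(T+1)(8m)^{2m}\,T^T\mu^{-8T}\theta^{m/2}\leq\mu^{-9T}2^{-m},
\end{equation}
the factor $T+1$ accounting for isolated vertices. In particular,
\begin{equation}
\label{eq.error}
\norm{\calM-U^*QU}\leq\mu^{-9T}2^{-\tau}\leq\mu^{21T^2}.
\end{equation}
In a left graph, $A$ is a separator. So either $\abs{A}>\abs{B}$, or else $A=B=V$ and there are no edges. Thus $U-\rmI$ strictly lowers the level, and~\eqref{eq.total} gives $\norm{U-\rmI}\leq\mu^{-9T}$. The finite Neumann series then gives $\norm{U^{-1}}\leq\mu^{-10T^2}$.

We now bound $Q$ from below. Consider a middle graph with $k\geq1$ paths and no trivial components. A component with $k'\geq2$ paths contributes at least $k'-1$ to $\ell=m-\abs{V}+k$, so $k\leq2\ell$. Summing degrees gives $2m\geq4\iota+2\abs{A\setminus B}$, so $\iota\leq\ell$. Therefore $m=\ell+\iota+\abs{A\setminus B}\leq4\ell$, and Lemma~\ref{lem.gain}(i) gives $\norm{H_G}\leq\theta^\ell\leq\theta^{m/4}$.

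Let $R_k$ be the sum of $[G]$ over such graphs with $m\leq\tau$, and let $R_0:=1$. The two kinds of trivial component sum to the operator $J:=\rmI+h$. This acts as $\rmI+E$ on functions that are odd in $\sigma$ and as $\rmI$ on even ones, so $J\succeq L^{-1}\rmI$. On level $w$, the operator $Q$ is the compression of $\sum_k\binom wkR_k\otimes J^{\otimes(w-k)}$. Here $R_k\succeq-\norm{R_k}L^kJ^{\otimes k}$, and since $k\leq2m$,
\begin{equation*}
\sum_{k\geq1}\binom wkL^k\norm{R_k}\leq\sum_{m=1}^{\tau}(8mTL)^{2m}\theta^{m/4}\leq\tfrac12.
\end{equation*}
Hence $Q\succeq\frac12L^{-T}\rmI$, and so $U^*QU\succeq\frac12L^{-T}\mu^{20T^2}\rmI\succeq\mu^{21T^2}\rmI$. Comparing with~\eqref{eq.error} completes the proof.
\end{proof}

Note that $N$ does not appear in~\eqref{eq.hyp}. This is essential for our result on NERFs, where $\mu$ will be a small constant and $N$ will be arbitrarily large.

\section{Constructing pseudoexpectations for sparse vectors}

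The variables $s_n$ in~\eqref{eq.SoS} are Boolean, whereas occupation numbers are unbounded. To bridge this gap, we reduce modulo two. Let
\begin{equation*}
\psi_\xi:=(-1)^{\omega(\xi)},\qquad b_\xi:=\tfrac12(1-\psi_\xi),\qquad\abs{b}:=\sum_\xi b_\xi,\qquad y(n):=b_{(n,1)}-b_{(n,-1)}.
\end{equation*}
For $S\subseteq\Xi$, we write $\psi^S$ and $b^S$ for the corresponding monomials. A \textit{pseudoexpectation of degree $t$ and sparsity $K_0$} is a linear functional $\pE$ on the real functions of $b\in\{0,1\}^\Xi$ such that
\begin{equation*}
\pE1=1,\qquad\pE p^2\geq0,\qquad\pE(K_0-\abs{b})p^2\geq0\qquad\text{whenever }\deg p\leq t.
\end{equation*}
We want one for which every real matrix $P$ with $N$ columns satisfies
\begin{equation}
\label{eq.match}
\bigl(\pE\norm{Py}^2\bigr)^{1/2}=\bigl(\rho\Tr[P(\rmI+E)P^*]\bigr)^{1/2}+O\bigl(\rho\sqrt N\norm{P}\bigr),
\end{equation}
with an absolute implied constant.

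To use Theorem~\ref{thm.gas}, we approximate $\psi_\xi$ by the polynomial $\tilde\psi_\xi:=\sum_{k=0}^r\binom{\omega(\xi)}{k}(-2)^k$, where $1\leq r\leq T$, and define $\tilde b$ and $\tilde y$ accordingly. Cauchy's formula gives
\begin{equation}
\label{eq.cauchy}
\psi_\xi-\tilde\psi_\xi=\frac1{2\pi\mathrm{i}}\oint_{\abs{\zeta}=4}(1+\zeta)^{\omega(\xi)}\,\frac{(-2/\zeta)^{r+1}}{\zeta+2}\,\mathrm{d}\zeta.
\end{equation}
So $\psi_\xi$, $\tilde\psi_\xi$ and their difference are integrals of the functions $e_{\zeta1_\xi}$, $\abs{\zeta}\leq4$, against measures of total variation at most $1$, $2$ and $2^{-r}$, respectively. These measures do not depend on $\xi$.

By~\eqref{eq.majorant} and Cauchy's estimate, the $\Lambda$-mass of the event $\omega(\xi)=k$ has modulus at most $\rme^3\rho^k$. The function $\omega(\xi)-\tilde b_\xi$ vanishes for $k\leq1$ and is $O(3^k)$, so $\Lambda\norm{\chi-\tilde y}^2=O(\rho^2N)$. By Theorem~\ref{thm.gas}, $(\Lambda\norm{\cdot}^2)^{1/2}$ is a seminorm on vectors of polynomials of degree at most $T$. The triangle inequality and~\eqref{eq.cov} now show that
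\begin{equation}
\label{eq.prematch}
\text{\eqref{eq.match} holds with $\Lambda$ and $\tilde y$ in place of $\pE$ and $y$.}
\end{equation}
Moreover, if $1\leq\abs{S}=k\leq T/2$, then $\Lambda(b^S)$ is the average of the mixed partial derivative $\partial_S\rme^{\calW}$ over $f\in[-2,0]^S$. Using~\eqref{eq.majorant} and Cauchy's estimate with radius $k$, we get
\begin{equation}
\label{eq.moments}
\abs{\Lambda(b^S)}\leq(\tfrac\rho2)^k\,\frac{k!}{k^k}\,\rme^{1+k+\rho k}\leq\rme^2k\,(\rme^\rho\tfrac\rho2)^k\leq1.
\end{equation}

We remove the truncation error in two ways. The first applies when $1/\mu$ exceeds a power of $\log N$, in which case entrywise estimates suffice.

\begin{theorem}
\label{thm.lift1}
There is an absolute constant $C_0$ with the following property. Let $E$ be $(\mu,L)$-incoherent, with $L\geq\max\{C_0,t,\log N\}$ and $\mu\geq1/N$. If $L^{C_0}\mu^{1/3}\leq\rho\leq1/L$, then there is a pseudoexpectation of degree $t$ and sparsity $K_0=(1+3/L)\rho N$ satisfying~\eqref{eq.match}.
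\end{theorem}

\begin{proof}
Take an even integer $k\in[L^5,2L^5]$, $r:=\lceil L^7\rceil$ and $T:=2kr$. For $C_0$ large, \eqref{eq.hyp} holds and $\rho N\geq L^{C_0}$. Let $\abs{p}_1$ be the sum of the absolute coefficients of $p$ in the basis $\{b^S\}$. This norm is submultiplicative, and it dominates the corresponding sum in the basis $\{\psi^S\}$.

For $\abs{S},\abs{S'}\leq2k$, replace the factors of $\psi^S\psi^{S'}$ by their approximations one at a time. By~\eqref{eq.cauchy}, each error is an integral of functions $e_f$ with $\int\abs{f}\leq48\rho k\leq k$. By~\eqref{eq.majorant}, the value of $\Lambda$ thus changes by at most $2^{12k-r}$ in total. Theorem~\ref{thm.gas} then gives
\begin{equation}
\label{eq.almost}
\Lambda(p^2)\geq-2^{12k-r}\abs{p}_1^2\qquad\text{whenever $p(b)$ has degree at most $2k$.}
\end{equation}

Let $u:=\abs{b}/K_0$. Expand $\abs{b}^{2k}$ in falling factorials and apply~\eqref{eq.moments}. Since the $2k$th moment of a Poisson variable of mean $a$ is at most $(a+2k)^{2k}$, this gives
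\begin{equation*}
\abs{\Lambda(u^{2k})}\leq2\rme^2k\Bigl(\frac{\rme^\rho\rho N+2k}{K_0}\Bigr)^{2k}\leq2\rme^2k\,\rme^{-2k/L}\leq\rme^{-L^4}.
\end{equation*}
Now let $\deg p\leq t$ and $\abs{p}_1=1$. With $\varepsilon:=\rme^{-L^4/4}$, we have
\begin{equation*}
(1-u)p^2=(1-u+u^k)p^2+\tfrac12(\varepsilon^{-1}u^k-\varepsilon p^2)^2-\tfrac12\varepsilon^{-2}u^{2k}-\tfrac12\varepsilon^2p^4.
\end{equation*}
The univariate polynomial $1-u+u^k$ is nonnegative, and its roots have modulus at most $2$. It is therefore a sum of two squares of polynomials with absolute coefficient sum at most $3^{k/2}$. So the first two terms are sums of squares of polynomials with $\abs{\cdot}_1\leq\rme^{O(L^6)}$, to which~\eqref{eq.almost} applies. Also $\abs{\Lambda(p^4)}\leq1$ by~\eqref{eq.moments}. Hence both $\Lambda(p^2)$ and $\Lambda((1-u)p^2)$ are at least $-\rme^{-L^3}$.

Let $\mathbb{E}_0$ be the average over the at most $(3N)^t$ points with $\abs{b}\leq t$. At these points $1-u\geq\frac12$. By M\"obius inversion, each coefficient of $p$ is a signed sum of at most $2^t$ of its values there, so $\mathbb{E}_0p^2\geq(6N)^{-3t}\geq\rme^{-4L^2}$. Thus
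\begin{equation*}
\pE:=(1-\rme^{-L^2})\Lambda+\rme^{-L^2}\mathbb{E}_0
\end{equation*}
is a pseudoexpectation of the required degree and sparsity. The entries of $\pE yy^*-\Lambda(\tilde y\tilde y^*)$ are $O(\rme^{-L^2})$, so~\eqref{eq.match} follows from~\eqref{eq.prematch}.
\end{proof}

When $\mu$ is a constant, entrywise errors are no longer negligible. We control them in operator norm instead.

\begin{theorem}
\label{thm.lift2}
For any $t,L\geq2$ and $0<\rho\leq\frac1{100}$, there exist $\mu>0$, $N_0$ and $C_1$ with the following property. If $N\geq N_0$ and $E$ is $(\mu,L)$-incoherent, then there is a pseudoexpectation of degree $t$ and sparsity $10\rho N$ that satisfies~\eqref{eq.match}, and for which every $v=\norm{Py}^2$ obeys $\pE(v-\pE v)^2\leq C_1N\norm{P}^4$.
\end{theorem}

\begin{proof}
Here $C_1$ denotes various constants depending only on $t$, $L$ and $\rho$. We will take $r$ large, set $T:=rt$, and then take $\mu$ small enough that, in particular, \eqref{eq.hyp} holds.

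Given a tensor $X$ with index set $I$, any nonempty sets $A,B$ with $A\cup B=I$ turn $X$ into an operator from functions of the $A$-indices to functions of the $B$-indices, block diagonal in the shared indices. Let $\norm{X}_*$ be the largest norm of these operators. If the index set $I'$ of $X'$ meets $I$, then the entrywise product, indexed by $I\cup I'$, satisfies
\begin{equation}
\label{eq.product}
\norm{XX'}_*\leq\norm{X}_*\norm{X'}_*.
\end{equation}
Indeed, given $A$ and $B$ covering $I\cup I'$, we may assume, after swapping the tensors, that $A$ meets $I$ and $B$ meets $I'$. The operator is then obtained by applying $X$ from $I\cap A$ to $I\cap(I'\cup B)$, followed by $X'$ from $I'\cap(I\cup A)$ to $I'\cap B$.

We first bound cumulants. For $q\leq2t+1$, let $f_l:=\zeta_l1_{\xi_l}$ with $\abs{\zeta_l}\leq4$, for $l\in[q]$. Expanding $\calW(\prod_l(1+f_l)-1)$ labels each root with a nonempty subset of $[q]$. Let $\calW_I$ collect the terms whose labels have union $I$, regarded as a tensor in $(\xi_l)_{l\in I}$. Once the signs of the $\xi_l$ are fixed, each term is a scalar times Kronecker deltas times the graph sum of a connected graph whose roots have been identified to at most $q$ vertices. Lemma~\ref{lem.gain}(ii) therefore gives
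\begin{equation*}
\norm{\calW_I}_*\leq C_1+\sum_{m=1}^{\tau}(C_1m)^{2m}\mu^{\max\{0,\,m/6-4q\}}.
\end{equation*}
For $m>48q$ the exponent is at least $m/12$, and $\tau^2\mu^{1/12}\to0$ as $\mu\to0$. So for small $\mu$ we have $\norm{\calW_I}_*\leq C_1$, with a constant that does not depend on $r$.

Since $\Lambda(\prod_{l\in I'}e_{f_l})=\prod_{\emptyset\neq I\subseteq I'}\rme^{\calW_I}$, the joint cumulant of $e_{f_1},\dotsc,e_{f_q}$ under $\Lambda$ is
\begin{equation*}
\prod_{l=1}^q\rme^{\calW_{\{l\}}}\sum_{\mathcal{H}}\prod_{I\in\mathcal{H}}(\rme^{\calW_I}-1),
\end{equation*}
where $\mathcal{H}$ runs over the connected hypergraphs on $[q]$ with edges of size at least two. By~\eqref{eq.product}, this tensor has $\norm{\cdot}_*\leq C_1$. Cumulants are multilinear, so by~\eqref{eq.cauchy}, the cumulant tensors of $\psi$ and of $\tilde\psi$ of order at most $2t+1$ have $\norm{\cdot}_*\leq C_1$, and they differ by at most $C_12^{-r}$.

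Next we pass to Wick polynomials. Let $W_S$ be the coefficient of $a^S$ in the formal series $\rme^{\ip{a}{\psi}}/\Lambda(\rme^{\ip{a}{\psi}})$. Every multilinear $p(\psi)$ equals $\sum_S\Lambda(\partial_Sp)W_S$, where $\partial_S$ now differentiates in $\psi$. Put $\norm{p}_\Lambda^2:=\sum_S[\Lambda(\partial_Sp)]^2$. The generating series yields the usual diagram formula: the mean of a product of Wick polynomials is a sum of products of cumulants, taken over the partitions of their indices in which no block lies inside a single factor.

The matrix $[\Lambda(W_SW_{S'})]_{\abs{S},\abs{S'}\leq t}$ is thus a submatrix of a bounded sum of tensor products of flattened cumulant tensors. It has norm at most $C_1$. It is also within $C_12^{-r}$ of its analogue for $\tilde\psi$, which is positive semidefinite by Theorem~\ref{thm.gas}. Applying this to $p-\Lambda(p)$ gives
\begin{equation}
\label{eq.almost2}
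\Lambda(p^2)\geq[\Lambda(p)]^2-C_12^{-r}\norm{p}_\Lambda^2\qquad\text{whenever }\deg p\leq t.
\end{equation}

To absorb the error, we add a little noise. Let $\pE$ be defined like $\Lambda$, but with $\calW(f)+\rho\int f$ in place of $\calW(f)$. The cumulant bounds above apply to it as well. With $\nu:=\rme^{-\rho^2}$ we have $\pE\psi^S=\nu^{\abs{S}}\Lambda(\psi^S)$, which amounts to multiplying each $\psi_\xi$ by an independent sign of mean $\nu$. Expanding $p$ about $\nu\psi$ and averaging over these signs gives
\begin{equation*}
\pE p^2=\sum_S(1-\nu^2)^{\abs{S}}\Lambda(p_S^2),\qquad p_S(\psi):=(\partial_Sp)(\nu\psi).
\end{equation*}
Here $\sum_S[\Lambda(p_S)]^2=\norm{p}_{\pE}^2$ and $\sum_S\norm{p_S}_\Lambda^2\leq2^t\norm{p}_{\pE}^2$. So for $r$ large, \eqref{eq.almost2} yields
\begin{equation}
\label{eq.coercive}
\pE p^2\geq\tfrac12(1-\nu^2)^t\norm{p}_{\pE}^2.
\end{equation}

Now apply the diagram formula for $\pE$ to the three factors $\abs{b}-\pE\abs{b}$, $p$ and $p$. The first factor has a single index, with a coefficient vector of norm $O(\sqrt N)$, and this index shares its block with at least one other. Every other block meets both copies of $p$. Hence
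\begin{equation*}
\bigl|\pE(\abs{b}-\pE\abs{b})p^2\bigr|\leq C_1\sqrt N\norm{p}_{\pE}^2.
\end{equation*}
By~\eqref{eq.moments}, $\pE\abs{b}\leq9\rho N$. Together with~\eqref{eq.coercive}, this gives $\pE(10\rho N-\abs{b})p^2\geq0$ for large $N$.

Finally, $v=\norm{Py}^2$ is a quadratic form in $\psi$ whose nonconstant Wick coefficients have Euclidean norm $O(\sqrt N\norm{P}^2)$. This gives the variance bound. By sign symmetry, $y$ and $\tilde y$ have mean zero, so $\norm{\Lambda(yy^*-\tilde y\tilde y^*)}\leq C_12^{-r}\leq\rho^2$ for large $r$. Since $\pE yy^*=\nu^2\Lambda(yy^*)+\frac12(1-\nu^2)\rmI$, the estimate~\eqref{eq.match} follows from~\eqref{eq.prematch}.
\end{proof}

\section{Barriers for arbitrary matrices}

A designed matrix need not be incoherent or tight; indeed, the construction of~\cite{KM} deliberately allows large inner products. For RIP, we handle this by observing that the property itself limits the number of large inner products involving any one column. A random subset of the columns then avoids nearly all of them.

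\begin{theorem}
\label{thm.RIP}
There is an absolute constant $C$ with the following property. Let $\Phi$ be any real $M\times N$ matrix satisfying~\eqref{eq.RIP}. If at least one of the two inequalities in~\eqref{eq.RIP} has a degree-$d$ proof, where $d\geq1$, then
\begin{equation*}
K\leq\bigl(2d\tfrac{\beta}{\alpha}\log 3N\bigr)^{C}\max\bigl\{M^{6/7},\ M(\tfrac MN)^{1/6}\bigr\}.
\end{equation*}
\end{theorem}

\begin{proof}
Scale so that $\beta=1$, and let $\eta:=c\alpha/(2d\log3N)$ for a small absolute constant $c$. Suppose that the conclusion fails with $C$ large. Since $K\leq M$, both $K$ and $N/M$ then exceed any prescribed fixed power of $1/\eta$. Put
\begin{equation*}
\lambda:=\eta N/M,\qquad\kappa:=\eta^{-5}/\lambda,\qquad\mu_0^{-2}:=\min\{K/2,\ \eta/\kappa\}.
\end{equation*}
Let $\Gamma:=\Phi^*\Phi$, and let $\Pi$ be its spectral projection for $[\lambda,\infty)$. Write $\Pi=Y^*Y$ and $\Gamma\Pi=Y^*\Delta Y$, where $Y$ has orthonormal rows and $\Delta\succeq0$. Since $\Gamma$ has rank at most $M$, we have $\Tr(\Gamma-\Gamma\Pi)\leq\eta N$. Since $\Pi\preceq\Gamma/\lambda$, every $K\times K$ principal submatrix of $\Pi$ has norm at most $1/\lambda=\eta^5\kappa$. Call distinct indices $n,n'$ \textit{close} if $\abs{\Pi(n,n')}>\mu_0\kappa$. Each index is close to fewer than $\mu_0^{-2}$ others, since otherwise such a submatrix would have a row of norm greater than $\kappa$.

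Sample each index independently with probability $\kappa$, and delete every sampled index that is close to another sampled index. Call the result $\Omega$, put $N':=\abs{\Omega}$, and let $\Gamma_\Omega$ and $\Pi_\Omega$ denote principal submatrices. The expected number of deletions is at most $\eta\kappa N$. The columns of $Y$ have squared norm at most $\eta^5\kappa$, so the matrix Chernoff bound~\cite{Tropp} shows that $\norm{\Pi_\Omega}>(1+\eta)\kappa$ with probability at most $M\exp(-\eta^{-3}/3)$. The diagonal entries of $\Gamma$ and $\Gamma\Pi$ lie in $[0,1]$, and $\kappa N=\eta^{-6}M$. By the inequalities of Markov and Chebyshev, we may therefore fix $\Omega$ so that $\norm{\Pi_\Omega}\leq(1+\eta)\kappa$, $N'=(1+O(\eta))\kappa N$, and
\begin{equation*}
\Tr\Gamma_\Omega=\kappa\Tr\Gamma+O(\eta N'),\qquad\Tr(\Gamma\Pi)_\Omega=\kappa\Tr\Gamma+O(\eta N').
\end{equation*}
Put $\Sigma:=Y_\Omega^{}Y_\Omega^*$. Since $\Gamma\succeq\Gamma\Pi$ and $\Sigma^2\succeq2\kappa\Sigma-\kappa^2\rmI$,
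\begin{equation*}
\kappa^{-1}\Tr(\Pi_\Omega\Gamma_\Omega)\geq\kappa^{-1}\Tr(\Delta\Sigma^2)\geq2\Tr(\Gamma\Pi)_\Omega-\kappa\Tr(\Gamma\Pi)\geq\Tr\Gamma_\Omega-O(\eta N').
\end{equation*}
Let $X$ be $\Pi_\Omega/\kappa$ with its diagonal removed. Its entries have modulus at most $\mu_0$, its spectrum lies in $[-\eta^5,1+\eta]$, and $\Tr(X\Gamma_\Omega)\geq\Tr\Gamma_\Omega-O(\eta N')$.

Take $E:=-(1-2\eta)X$ if the lower inequality has a proof, and $E:=X/\eta$ otherwise. In either case, $E$ is $(\mu,L)$-incoherent with $\mu:=\mu_0/\eta$ and $L:=2/\eta$. As $\alpha N'\leq\Tr\Gamma_\Omega\leq N'$, we have in the two cases, respectively,
\begin{equation}
\label{eq.objective}
\Tr[(\rmI+E)\Gamma_\Omega]=O(\eta N'),\qquad\Tr[(\rmI+E)\Gamma_\Omega]\geq\frac{\alpha N'}{2\eta}.
\end{equation}
We apply Theorem~\ref{thm.lift1} in dimension $N'$, with $t:=2d+2$ and $\rho:=\eta K/N'\leq2\eta^7$. Its hypothesis $\rho\geq L^{C_0}\mu^{1/3}$ asks that $K/M$ exceed a fixed power of $1/\eta$ times $\max\{K^{-1/6},(M/N)^{1/6}\}$. This holds because we supposed that the conclusion fails. We obtain a pseudoexpectation of sparsity $K_0=(1+O(\eta))\rho N'\leq K-1$.

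Now substitute into the proof~\eqref{eq.SoS}. For $n\in\Omega$, put $x_n:=y(n)/\sqrt{K_0}$ and $s_n:=y(n)^2$. Let $a:=1-\norm{y}^2/K_0$. At one index $n_1\notin\Omega$, put $s_{n_1}:=1$ and $x_{n_1}:=\pm\sqrt a$, and set all other variables to zero. The defining equations hold, even where $\sqrt a$ is imaginary. After averaging over the sign, each square becomes $p^2+ap'^2$ for real polynomials $p,p'$ in $b$ of degree at most $2d$. Moreover,
\begin{equation*}
g=(K-1-K_0)+K_0a,\qquad K_0a=(K_0-\abs{b})+2\sum_n\bigl(b_{(n,1)}b_{(n,-1)}\bigr)^2.
\end{equation*}
So $\pE$ is nonnegative on the right side of~\eqref{eq.SoS}. The proved inequality is therefore satisfied by the number
\begin{equation}
\label{eq.value}
K_0^{-1}\pE\norm{\Phi_\Omega y}^2+\norm{\varphi_{n_1}}^2\,\pE a.
\end{equation}
We have $0\leq\pE a=O(\eta)$, by~\eqref{eq.match} with $P=\rmI$. Splitting $\Omega$ into sets of size at most $K$ gives $\norm{\Phi_\Omega}^2\leq2N'/K$, so the error in~\eqref{eq.match} with $P=\Phi_\Omega$ is $O(\sqrt{\eta\rho N'})$. By~\eqref{eq.objective}, the number~\eqref{eq.value} is $O(\eta)<\alpha$ in the first case, and at least $\alpha/(4\eta)>\beta$ in the second. Either way, we have a contradiction.
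\end{proof}

To interpret this result, fix $\beta/\alpha$ and $\varepsilon>0$, and let $N$ be polynomial in $M$. If $N\geq M^{13/7}$, then every proof at sparsity $M^{6/7+\varepsilon}$ has degree $M^{\Omega(\varepsilon)}$. If only $N\geq M^{1+\varepsilon}$, the same degree is needed to reach the sparsity $M/\mathrm{polylog}(N)$ attained by random matrices.

Sampling is of no use for frames of bounded redundancy, since a constant fraction of the Gram matrix may sit in a few entries per row. This is typical of constructions from expander codes. Instead, we separate off the sparse part of the frame and absorb it into a change of variables, which increases sparsity by only a constant factor. Since sparse structure can occur at many scales at once, we make this separation in a limit.

We use the following standard facts~\cite{BO}. Given a free ultrafilter, the norm-bounded sequences of complex square matrices, modulo those whose normalized Frobenius norm tends to zero, form a von Neumann algebra with faithful normal trace $\operatorname{tr}:=\lim\frac1N\Tr$. A self-adjoint element with spectrum in a closed interval has self-adjoint representatives with spectrum in that interval. A unital $*$-subalgebra is dense in its weak closure $\mathcal{L}$ in the norm $(\operatorname{tr}X^*X)^{1/2}$. Finally, there is a conditional expectation $\mathcal{E}$ onto $\mathcal{L}$, namely a positive, unital, trace-preserving $\mathcal{L}$-bimodule map, which is the orthogonal projection for this norm.

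\begin{theorem}
\label{thm.NERF}
For any $d,R\geq1$ and $0<\varepsilon<1$, there exists $M_0$ with the following property. Let $\Phi$ be any real $M\times N$ matrix with $M\geq M_0$ and $N\leq RM$, and let $M\leq K\leq(1-\varepsilon)N$. If the lower bound in~\eqref{eq.NERF} has a degree-$d$ proof, then $\alpha\leq\varepsilon\norm{\Phi}^2$. In particular, every valid upper bound $\beta$ satisfies $\beta/\alpha\geq1/(R\varepsilon)$.
\end{theorem}

\begin{proof}
Averaging~\eqref{eq.NERF} over $\calK$ gives $\beta\geq\frac KN\norm{\Phi}^2\geq\norm{\Phi}^2/R$, so the last claim follows from the first. Suppose there is a sequence of counterexamples with $M\to\infty$ and $\norm{\Phi}=1$. We may lower $\alpha$ to $\varepsilon$. Then $\Phi\Phi^*\succeq\varepsilon\rmI$, and the projection $\Pi$ onto the range of $\Phi^*$ has rank at least $N/R$. We suppress the sequence index and take all limits along a free ultrafilter.

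Let $\mathcal{A}$ be the $*$-algebra represented by bounded sequences with a uniformly bounded number of nonzero entries in each row and column. Let $\mathcal{E}$ be the conditional expectation onto its weak closure. With $\eta:=\varepsilon/(10R)$, put
\begin{equation*}
Y_0:=(\mathcal{E}(\Pi)+\eta\rmI)^{1/2},\qquad X:=Y_0^{-1}(\Pi+\eta\rmI)Y_0^{-1}.
\end{equation*}
Then $\mathcal{E}(X)=\rmI$, $\frac\eta2\rmI\preceq X\preceq\frac2\eta\rmI$ and $Y_0XY_0=\Pi+\eta\rmI$. Entrywise conjugation preserves $\mathcal{A}$, so it commutes with $\mathcal{E}$ and fixes $X$ and $Y_0$. Taking real parts, we may thus represent $X$ by real symmetric matrices obeying the same bounds. Likewise, we may choose a real $Y\in\mathcal{A}$ so close to $Y_0$ that
\begin{equation}
\label{eq.aligned}
\operatorname{tr}[(\rmI-\Pi)YXY^*]<2\eta,\qquad\operatorname{tr}[\Pi YXY^*]>\frac1{2R}.
\end{equation}
Let the integer $D$ bound both $\norm{Y}$ and the number of nonzero entries in any row or column of $Y$. Choose $\rho\leq\varepsilon/(100D)$ so small that the error in~\eqref{eq.match} is at most $\frac1{10}\sqrt{\eta\rho N}$ whenever $\norm{P}\leq D$. Let $\mu\leq\eta/4$ be given by Theorem~\ref{thm.lift2} for this $\rho$, with $L:=4/\eta$ and $t:=6dD$.

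We claim that $X-\rmI$ has $(\mu,L)$-incoherent representatives. Let $X'$ retain only those entries of $X-\rmI$ whose modulus exceeds $\mu$. There are at most $L^2/\mu^2$ of them in each row and column, so $X'\in\mathcal{A}$. Since $X-\rmI$ is orthogonal to $\mathcal{A}$, we have $\operatorname{tr}X'^2=\operatorname{tr}X'(X-\rmI)=0$. Hence $X'$ has $o(N)$ nonzero entries. For the same reason, the diagonal of $X-\rmI$ represents zero. Form $E$ from $X-\rmI$ by zeroing the rows and columns that meet the support of $X'$, and then zeroing the diagonal. The first step preserves the spectral bounds, and the second changes them by at most $\mu$. So $E$ is $(\mu,L)$-incoherent, and it still represents $X-\rmI$.

Let $\pE$ be given by Theorem~\ref{thm.lift2}, and put $x:=Yy$. By~\eqref{eq.match} and~\eqref{eq.aligned}, along the ultrafilter we have
\begin{equation}
\label{eq.split}
\pE\norm{(\rmI-\Pi)x}^2\leq3\eta\rho N,\qquad\pE\norm{\Pi x}^2\geq\frac{\rho N}{3R}.
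\end{equation}
Let $z:=(\Phi\Phi^*)^{-1}\Phi x$, so that $\Phi^*z=\Pi x$. Let $s_n$ be the maximum of the bits $b_{(n',\pm1)}$ with $Y(n,n')\neq0$, or zero if there are none. Then $s_n$ is Boolean, depends on at most $2D$ bits, and satisfies $(1-s_n)x_n=0$. Consequently,
\begin{equation}
\label{eq.erased}
\sum_n(1-s_n)\ip{z}{\varphi_n}^2=\norm{(\rmI-\Pi)x}^2-\sum_n\bigl(s_n((\rmI-\Pi)x)_n\bigr)^2.
\end{equation}
Also, $D\abs{b}-\sum_ns_n$ is a sum of nonnegative functions of at most $2D$ bits, each of which is the square of such a function. Since $N-K\geq10D\rho N$, the polynomial $g$ equals $D(10\rho N-\abs{b})$ plus a sum of these squares.

Our $z$ is not a unit vector, so we homogenize. Evaluate~\eqref{eq.SoS} at $\pm z/\norm{z}$, average, and multiply by $\norm{z}^{2d}$. Splitting each polynomial into its even and odd parts turns each square into $p^2+\norm{z}^2p'^2$, for polynomials $p,p'$ of degree at most $d$ in each of $z$ and $s$. The resulting identity extends to $z=0$ by continuity. Applying $\pE$ and using~\eqref{eq.erased} gives
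\begin{equation*}
\pE v^{d-1}w\geq0,\qquad\text{where }v:=\tfrac1N\norm{z}^2,\quad w:=\tfrac1N\bigl(\norm{(\rmI-\Pi)x}^2-\varepsilon\norm{z}^2\bigr).
\end{equation*}

Both $v$ and $w$ are quadratic forms in $\psi$ of norm $O(1/N)$, and $\norm{\psi}^2=2N$. So for some $C_2$ independent of $N$, the functions $C_2\pm v$ and $C_2\pm w$ are sums of squares of linear forms. Expanding products of these functions shows that $\pE$ is bounded, independently of $N$, on monomials in $v$ and $w$ of degree at most $2d$. By Theorem~\ref{thm.lift2}, $\pE(v-\pE v)^2=O(1/N)$. The Cauchy--Schwarz inequality for $\pE$ then gives
\begin{equation*}
\pE v^{d-1}w=(\pE v)^{d-1}\,\pE w+o(1).
\end{equation*}
But $\norm{z}^2-\norm{\Pi x}^2$ is a positive semidefinite form, so~\eqref{eq.split} yields $\pE v\geq\rho/(3R)$ and $\pE w\leq-\varepsilon\rho/(30R)$. This is a contradiction.
\end{proof}

\section*{Conclusions and future work}

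Structure in a matrix can make its submatrices much easier to analyze. Theorems~\ref{thm.RIP} and~\ref{thm.NERF} show that, for low-degree sum-of-squares proofs, no amount of structure closes the gap with random matrices. They do not rule out explicit constructions whose analysis has no low-degree translation, and Theorem~\ref{thm.RIP} says nothing when $N/M$ is at most a fixed power of $\log N$.

Several questions remain. We do not know whether the exponent $6/7$ is sharp. Replacing $\frac13$ by a larger constant $a$ in Lemma~\ref{lem.gain} would lower it to $2/(2+a)$. Theorem~\ref{thm.NERF} gives no rate: how fast must the provable condition number grow, and what happens when the degree grows with $M$? Finally, can some efficient verification procedure outside this hierarchy certify even one family of near-optimal restricted isometries?

\end{document}
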